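\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Que}{Question}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DC}{\mathcal{C}_n}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bcw}{\beta_{\mathrm{CW}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}

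\title{Spectral Gaps for Tensor Ising Models with Large Hessians\\ and the Mixing Threshold of the $p$-Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every large $p$, we locate the temperature at which Glauber dynamics for the Ising $p$-spin glass stops mixing rapidly from its worst initial state, up to a relative error of $p^{-1/4}$. The critical inverse temperature is that of the tensor Curie--Weiss model divided by $\sqrt{2\log 2}$, and so is asymptotic to $\frac{\log p}{2p\sqrt{2\log 2}}$. Below this value the spectral gap is close to one, and above it the gap is exponentially small. The main tool is a deterministic spectral gap criterion for tensor Ising models which allows the Hessian of the potential to be large.
\end{abstract}

\section{Introduction}
Most general criteria for rapid mixing on the hypercube $\DC=\{-1,1\}^n$ ask that the interactions be small in some norm. For quadratic potentials the relevant norm is spectral \cite{EKZ}. For potentials of higher degree, Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV} require a uniformly small Hessian. Mikulincer and Piana \cite{MP} require a small injective norm, and use stochastic localization with non-Gaussian tilts to obtain explicit constants for quartic tensors. The main test case for these criteria is the $p$-spin glass, and there they have not matched the known lower bounds, even in order of magnitude.

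This paper closes that gap for large $p$. In summary:
\begin{itemize}
\item We prove a spectral gap criterion for tensor Ising models in which the Hessian may grow with the degree, and in which some hypotheses may fail on a set that the dynamics leaves quickly.
\item We show that the $p$-spin glass has no traps until the Curie--Weiss fixed point equation, with coupling set by the ground state energy, has a nonzero solution.
\item We deduce the worst-case mixing threshold, with its leading constant and its lower order corrections.
\end{itemize}

\paragraph{Glauber dynamics.}
Let $V:\DC\to\RR$ and let $\mu\propto e^{V}$ be a probability measure. Glauber dynamics resamples each coordinate at rate one from its conditional law. We identify functions on $\DC$ with multilinear polynomials, so that $\partial_if$ is both the usual and the discrete derivative, and does not depend on $x_i$. The conditional mean and variance of $x_i$ are
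\[
m_i=\tanh(\partial_iV),\qquad s_i=1-m_i^2 .
\]
The generator and the Dirichlet form are
\[
\cL f=\sum_i(m_i-x_i)\partial_if,\qquad
\cE(f)=\sum_i\EE_\mu\big[s_i(\partial_if)^2\big]=\sum_{\{x,y\}}\frac{\mu(x)\mu(y)}{\mu(x)+\mu(y)}\big(f(x)-f(y)\big)^2,
\]
where the last sum is over the edges of $\DC$. The spectral gap is $\gap=\inf_f\cE(f)/\var_\mu(f)$, and it equals $1$ for the uniform measure. It controls the worst-case total variation mixing time through
\begin{equation}\label{eq:tmix}
\frac{\log 2}{\gap}\le t_{\mathrm{mix}}(1/4)\le\frac1{\gap}\log\frac{4}{\min_x\mu(x)},
\end{equation}
see \cite{LP}. One unit of time corresponds to $n$ updates on average.

\paragraph{The $p$-spin glass.}
For independent standard Gaussians $g_S$, set
\[
H(x)=\frac{\sqrt{p!}}{n^{(p-1)/2}}\sum_{S\subset[n],\,|S|=p}g_S\prod_{i\in S}x_i,\qquad \mu_\beta\propto e^{\beta H}.
\]
This is the Gaussian tensor Ising model with zero diagonal, normalized so that $\var\, H(x)\sim n$. A dimension-free gap is known when $\beta\le c/\sqrt{p^3\log p}$ \cite{ABXY,AJKPV}. In the other direction, Kouraich and Warzel \cite{KW} proved exponentially slow mixing when $p$ is large and $\beta\ge C\log(p)/p$. They left the location of the transition as an open problem.

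\begin{Que}
At which temperature does Glauber dynamics for $\mu_\beta$ stop mixing rapidly?
\end{Que}

A criterion that needs a small Hessian cannot answer this. At a typical point, every row of $\beta\nabla^2H$ has length about $\beta p$, which is of order $\log p$ on the scale of \cite{KW}.

\paragraph{Contributions.}
The tensor Curie--Weiss measure, proportional to $\exp\big(bn|\frac1n\sum_ix_i|^p\big)$, mixes slowly once $b$ exceeds
\[
\bcw(p)=\min_{0<r<1}\frac{\artanh r}{p\,r^{p-1}},
\]
see \cite[Proposition 5.1]{MP} and \cite{SMZ}. For large $p$, the maximum of $H/n$ is close to $E_*:=\sqrt{2\log2}$. Our main result says that the spin glass slows down together with the Curie--Weiss model of the same ground state energy. Define
\begin{equation}\label{eq:betap}
\beta_p:=\frac{\bcw(p)}{\sqrt{2\log 2}}=\frac{\log p+\log\log p+1+\log2+o_p(1)}{2p\sqrt{2\log2}} .
\end{equation}

\begin{Thm}\label{thm:main}
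There is $p_0$ such that for every $p\ge p_0$ and every fixed $\beta\geq 0$, Glauber dynamics for $\mu_\beta$ satisfies the following with probability tending to one as $n\to\infty$.
\begin{enumerate}
\item[(i)] If $\beta\le(1-p^{-1/4})\beta_p$, then $\gap\ge1-p^{-1/3}$ and $t_{\mathrm{mix}}(1/4)=O(n)$.
\item[(ii)] If $\beta\ge(1+p^{-1/4})\beta_p$, then $\gap\le e^{-cn}$ for some $c=c(p,\beta)>0$.
\end{enumerate}
\end{Thm}

Thus the gap stays almost at its infinite temperature value until the threshold, and then collapses. The window is narrow enough to determine every term displayed in \eqref{eq:betap}. Part (i) is the main new result. Part (ii) refines the bottleneck argument of \cite{KW}, which already gives the leading constant on the slow side for the version of the model with diagonal terms.

Part (i) comes from a deterministic statement, for which we need two definitions. For $x\in\DC$ and $z\in\RR^n$, let
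\[
\|z\|_x^2=|z|^2+\frac pn\langle x,z\rangle^2 .
\]
The second term accounts for the radial direction, in which a homogeneous polynomial has its largest derivatives. Next, call a set $B\subset\DC$ \emph{$K$-transient} for $\mu$ if
\[
\EE_\mu[\one_B\vphi^2]\le\frac Kn\big(\cE(\vphi)+\EE_\mu[\vphi^2]\big)\qquad\text{for all }\vphi:\DC\to\RR .
\]

\begin{Thm}\label{thm:criterion}
Let $n\ge p\ge3$ and $M,K\ge1$. Let $V$ be a homogeneous multilinear polynomial of degree $p$, and let $\mu\propto e^V$. Write $J=\nabla^2V(x)$ and $T=\nabla^3V(x)$, and assume the following.
\begin{itemize}
\item[(A)] For all $x\in\DC$ and all vectors with $\|z_j\|_x\le1$,
\[
|J[z_1,z_2]|\le M,\qquad |T[z_1,z_2,z_3]|\le M\sqrt{p/n},\qquad \|T[z_1,\cdot,\cdot]\|_{\HS}\le M\sqrt p .
\]
\item[(B)] For all $x$ outside some $K$-transient set $B$,
\[
|\nabla V(x)|^2\le\frac{M^2n}{p},\qquad \max_i|Je_i|\le M,\qquad \sum_{i,j}\Big(|J_{ij}|-\frac M{\sqrt n}\Big)_+^4\le\frac{M^4}{p^2}.
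\]
\end{itemize}
Then
\[
\gap\ge1-\frac{CM^4}{\sqrt p}-\frac{C'}{\sqrt n},
\]
where $C$ is universal and $C'$ depends only on $p$, $M$ and $K$.
\end{Thm}

Here $M$ may be as large as a small multiple of $p^{1/8}$. The reason is that the entries of $J$ are homogeneous of degree $p-2$, so they decorrelate $p-2$ times faster than a single spin does. Euler's identity and an integration by parts turn this into a gain of a power of $p$.

Theorem \ref{thm:main} has three limitations. It says nothing about small $p$, and for a fixed large $p$ it leaves a window around $\beta_p$. Also, it gives mixing in $O(n^2)$ updates, whereas we expect $O(n\log n)$.

\paragraph{Further related works.}
The threshold studied here lies far below the shattering threshold, which is predicted to be about $\sqrt{2\log(p)/p}$; see \cite{GJK,ElA} for rigorous results. For spherical models, slow mixing caused by rare metastable states was predicted in \cite{BBM} and proved in \cite{BJ}. For $p=2$, a spectral gap throughout $\beta<1$ was recently announced in \cite{OAI}; see also \cite{DHMR}.

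Several of our tools come from earlier work. The integrated Bochner method for jump processes was developed in \cite{BCDP}. Wang \cite{Wang} applied it to Ising models through a two-spin computation, of which \eqref{eq:twospin} below is a variant; see also \cite{BLO,GSZ}. Transience is a Hardy-type inequality of the kind produced by Lyapunov functions \cite{BBCG}. The argument of \cite{OAI} also controls an exceptional event under $f^2\mu$ by the Dirichlet form. We prove transience by studying locally stationary measures, a viewpoint taken from \cite{LMRRW}. Tracking the drift of the energy is in the spirit of \cite{BGJ}. The clustering of high energy configurations is the overlap gap argument used in \cite{GJK}, and bounding a state by many replicas is in the spirit of \cite{Subag}.

\paragraph{Overview.}
Section \ref{sec:tensors} collects estimates on Gaussian tensors. Section \ref{sec:transient} shows that the exceptional sets are transient below $\beta_p$. Section \ref{sec:gap} proves Theorem \ref{thm:criterion} and Theorem \ref{thm:main}(i), and Section \ref{sec:CW} proves Theorem \ref{thm:main}(ii). The expansion \eqref{eq:betap} is derived in Appendix \ref{sec:app}.

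\paragraph{Conventions.}
We write $\ell=\log p$ and $\eps=p^{-1/4}$. Outside Section \ref{sec:criterion}, $p$ exceeds a large universal constant and $n$ is large in terms of $p$ and $\beta$. The positive constants $C,c$ are universal. The positive constants $C',c'$ may depend on $p$ and $\beta$, but not on $n$. ``With high probability'' means with probability tending to one as $n\to\infty$.

The Hamming distance is $d(x,y)$, the overlap is $\rho(x,y)=\langle x,y\rangle/n$, and $x^{\oplus i}$ is $x$ with coordinate $i$ flipped. The binary entropy is $\ent(\theta)$. A Hamming ball of radius $\theta n\le n/2$ has at most $e^{n\,\ent(\theta)}$ points, and $\ent(1/p)\le2\ell/p$.

\section{Gaussian tensors}\label{sec:tensors}
Let $\tilde H(x)=n^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}$, with independent standard Gaussian coefficients. Its multilinear part has the law of $H$ and is independent of the remaining terms. Hence, for every linear functional $\lambda$ on polynomials,
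\begin{equation}\label{eq:compare}
\var\,\lambda(H)\le\var\,\lambda(\tilde H),\qquad\text{where }\ \EE[\tilde H(x)\tilde H(y)]=n\big(\langle x,y\rangle/n\big)^p .
\end{equation}
At a point of $\DC$ the remaining terms have variance at most $C'$, so $\EE[H(x)H(y)]=n\rho(x,y)^p+O_p(1)$ on $\DC$. For sets $I,I'\subset[n]$ with $r=|I\cup I'|$, counting the sets $S\supset I\cup I'$ gives
\begin{equation}\label{eq:cov}
\big|\EE[\partial_IH(x)\,\partial_{I'}H(x)]\big|\le p^rn^{1-r},\qquad x\in\DC .
\end{equation}
We use Gaussian concentration \cite{BLM} in the following form. If $X$ is a Gaussian vector and $\Phi$ is $1$-Lipschitz for some norm, then $\PP(\Phi(X)\ge\EE\Phi(X)+t)\le e^{-t^2/2\sigma^2}$. Here $\sigma^2$ is the largest variance of $\langle W,X\rangle$ over the dual unit ball.

\subsection{Derivatives as multilinear forms}
\begin{Lem}\label{lem:global}
With high probability, for all $x\in\DC$, all $k\in\{1,2,3\}$ and all vectors with $\|z_j\|_x\le1$,
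\[
|H(x)|\le1.2\,n,\qquad|\nabla^kH(x)[z_1,\dots,z_k]|\le Cp^{k/2}n^{1-k/2},\qquad\|\nabla^3H(x)[z_1,\cdot,\cdot]\|_{\HS}\le Cp^{3/2}.
\]
\end{Lem}
\begin{proof}
The first claim is a union bound, since $1.2^2/2>\log2$.

For the second, differentiate the kernel in \eqref{eq:compare} along $z_1,\dots,z_k$ in each variable and set $y=x$. We get one term for each partial matching between two copies of $[k]$, so at most $34$ terms. A matching with $t$ pairs contributes at most
\[
p^{2k-t}\,n\prod_{(i,j)\text{ matched}}\frac{|z_i||z_j|}{n}\prod_{i\text{ unmatched}}\frac{|\langle z_i,x\rangle|}{n}\le p^kn^{1-k},
\]
since there are $2(k-t)$ unmatched indices. So the variance is at most $34p^kn^{1-k}$. Now take a union bound over $x$ and over $\frac16$-nets, of size at most $13^n$, in the unit sphere of $\|\cdot\|_x$.

For the third claim, fix $x$ and $z_1$. The variance bound just obtained and $\|e_j\|_x^2\le2$ give $\EE\|\nabla^3H(x)[z_1,\cdot,\cdot]\|_{\HS}\le12p^{3/2}$. By \eqref{eq:cov}, the covariance matrix of the third derivatives has absolute row sums at most $C'n^{-2}$. Thus the norm exceeds its mean by $1$ with probability at most $e^{-c'n^2}$. A union bound over $x$ and a $\frac12$-net finishes the proof.
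\end{proof}

We record two consequences. By Euler's identity $\langle x,\nabla H\rangle=pH$, the vector $\nabla H-pHx/n$ is the projection of $\nabla H$ onto $x^\perp$. The norms $\|\cdot\|_x$ and $|\cdot|$ agree on $x^\perp$, so
\begin{equation}\label{eq:grad}
\sum_i\Big(x_i\partial_iH(x)-\frac{pH(x)}n\Big)^2\le Cpn,\qquad|\nabla H(x)|^2\le Cpn+\frac{p^2H(x)^2}{n}\le Cp^2n .
\end{equation}
By multilinearity, the last bound extends to $[-1,1]^n$. Therefore
\begin{equation}\label{eq:lip}
|H(x)-H(y)|\le Cp\sqrt{n\,d(x,y)},\qquad x,y\in\DC .
\end{equation}

\subsection{Concentration of the Hessian}
Set $M=\ell^4$. Let $B_{\mathrm{Hess}}$ be the set of $x\in\DC$ at which $J=\frac\ell p\nabla^2H(x)$ violates one of the last two inequalities in hypothesis (B).

\begin{Lem}\label{lem:hess}
With high probability, $|B_{\mathrm{Hess}}|\le2^ne^{-2n\ell^3/p}$.
\end{Lem}
\begin{proof}
Fix $x$. By \eqref{eq:cov}, each $J_{ij}$ has variance at most $\ell^2/n$, so $\EE|Je_i|\le\ell$. Moreover, the covariance matrix of $Je_i$ has absolute row sums at most $2\ell^2p/n$. Concentration gives $\PP(|Je_i|>M)\le e^{-cn\ell^6/p}$.

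Next let $Y=\big(\sum_{i,j}(|J_{ij}|-M/\sqrt n)_+^4\big)^{1/4}$. This function of $J$ is $1$-Lipschitz for the entrywise $4$-norm. For a standard Gaussian $g$, we have $\EE Y^4\le\ell^4\,\EE(|g|-\ell^3)_+^4\le p^{-2}$. If $W$ is symmetric with entrywise $\frac43$-norm at most $1$, then by H\"older's inequality
\[
\sum_{i,j}W_{ij}^2\le1,\qquad\sum_i\Big(\sum_j|W_{ij}|\Big)^2\le\sqrt n,\qquad\Big(\sum_{i,j}|W_{ij}|\Big)^2\le n .
\]
So \eqref{eq:cov} yields
\[
\var\langle W,J\rangle\le\frac{\ell^2}{p^2}\Big(\frac{2p^2}{n}+\frac{4p^3\sqrt n}{n^2}+\frac{p^4n}{n^3}\Big)\le\frac{3\ell^2}{n}.
\]
Hence $\PP(Y>M/\sqrt p)\le e^{-cn\ell^6/p}$. Altogether $\EE|B_{\mathrm{Hess}}|\le2^n(n+1)e^{-cn\ell^6/p}$, and Markov's inequality applies.
\end{proof}

\subsection{Configurations of high energy}
\begin{Lem}\label{lem:replicas}
Let $k=\lfloor\sqrt p\rfloor$. With high probability the following hold.
\begin{enumerate}
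\item[(a)] Every connected subset of $\{x\in\DC:H(x)\ge0.99n\}$ has diameter less than $n/p$.
\item[(b)] If $x^{(1)},\dots,x^{(k)}$ have pairwise distances at most $n/p$, then
\[
\sum_{a}H(x^{(a)})\le\Big(1+\frac{C\ell}{\sqrt p}\Big)E_*\,n\,\Big(\sum_{a,b}\rho(x^{(a)},x^{(b)})^p\Big)^{1/2}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
If $d(x,y)=\lfloor n/p\rfloor$, then $\rho(x,y)^p\le0.14$. By \eqref{eq:compare},
\[
\PP\big(H(x)+H(y)\ge1.98n\big)\le\exp\Big(-\frac{1.98^2\,n}{4\cdot1.14}\Big)\le e^{-0.85n}.
\]
There are at most $2^ne^{2n\ell/p}\le e^{0.7n}$ such pairs. So with high probability no two points of $\{H\ge0.99n\}$ are at this distance. The distance from a fixed point changes by one at each step of a path, and (a) follows.

In (b) there are at most $2^ne^{2n\ell/\sqrt p}$ tuples, and the sum has variance at most $n\sum_{a,b}\rho(x^{(a)},x^{(b)})^p$. A union bound gives the claim.
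\end{proof}

\section{Transient sets}\label{sec:transient}
In this section $\beta\le(1-\eps)\beta_p$ and $\mu=\mu_\beta$, and we work on the events of Section \ref{sec:tensors}. By \eqref{eq:betap}, $2\beta p\le0.9\,\ell$.

Call a set $A$ \emph{repelling} if $\cE(\vphi)\ge c'n\,\EE_\mu[\vphi^2]$ for every $\vphi$ supported in $A$. Call it \emph{transient} if it is $C'$-transient. A union of a bounded number of transient sets is transient.

\subsection{Locally stationary measures}
\begin{Lem}\label{lem:cutoff}
Let $\delta>0$ be independent of $n$. If the $\delta n$-neighborhood of $B$ is repelling, then $B$ is transient.
\end{Lem}
\begin{proof}
Let $\chi(x)=(1-d(x,B)/\delta n)_+$. On an edge $\{x,y\}$,
\[
\big((\chi\vphi)(x)-(\chi\vphi)(y)\big)^2\le2\big(\vphi(x)-\vphi(y)\big)^2+2(\delta n)^{-2}\vphi(x)^2 ,
\]
and the weight of the edge in $\cE$ is at most $\mu(x)$. Therefore
\[
c'n\,\EE_\mu[\one_B\vphi^2]\le\cE(\chi\vphi)\le2\cE(\vphi)+2\delta^{-2}n^{-1}\EE_\mu[\vphi^2].\qedhere
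\]
\end{proof}

Since $\cE(|\vphi|)\le\cE(\vphi)$, to show that a set is repelling it suffices to consider $\vphi\ge0$ with $\EE_\mu[\vphi^2]=1$. For such $\vphi$ we write $\nu=\vphi^2\mu$, and we let $m^\nu_i$ be the conditional mean of $x_i$ under $\nu$ given the other coordinates.

\begin{Lem}\label{lem:local}
We have $\EE_\nu|m^\nu-m|^2\le4\cE(\vphi)$.
\end{Lem}
\begin{proof}
Consider an edge in direction $i$ with $\nu$-mass $w>0$. Write the conditional probabilities of $x_i=1$ under $\mu$ and $\nu$ as $\sin^2\alpha$ and $\sin^2\gamma$, with $\alpha,\gamma\in[0,\pi/2]$. The edge contributes $w\sin^2(\gamma-\alpha)$ to $\cE(\vphi)$. On the other hand, $m_i^\nu-m_i=2\sin(\gamma-\alpha)\sin(\gamma+\alpha)$ on this edge. Sum over the edges.
\end{proof}

\subsection{Energy shells}
For $t\in\RR$ let $A_t=\{x:|H(x)/n-t|\le1/p\}$, and put $y_i=x_i\partial_iH(x)$. By \eqref{eq:grad}, there is a universal $C_1\ge1$ such that
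\begin{equation}\label{eq:fields}
\sum_i(y_i-pt)^2\le C_1pn\qquad\text{on }A_t .
\end{equation}
Set $C_0=4\sqrt{C_1}$. The next proposition is where the value of $\beta_p$ enters.

\begin{Prop}\label{prop:shell}
If $C_0/\sqrt p\le|t|\le1.2$, then $A_t$ is repelling.
\end{Prop}
\begin{proof}
Suppose that $\vphi\ge0$ is supported in $A_t$, with $\EE_\mu[\vphi^2]=1$ and $\cE(\vphi)\le\eta n$. We derive a contradiction when $\eta=\eta(p)>0$ is small enough.

The first two cases use the drift of the energy,
\[
D:=-\cL H=\sum_i\psi(y_i),\qquad\psi(y)=y\big(1-\tanh(\beta y)\big).
\]
Since $\partial_iH$ does not depend on $x_i$, we have $\EE_\nu D=\EE_\nu\langle m^\nu-m,\nabla H\rangle$. By Lemma \ref{lem:local} and \eqref{eq:grad}, $|\EE_\nu D|\le Cp\sqrt\eta\,n$. It is therefore enough to show that $D\le-n/8$ throughout $A_t$, or that $D\ge n/8$ throughout $A_t$.

\medskip\noindent\emph{Case 1: $t\le-C_0/\sqrt p$.}
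Since $\psi(y)\le y$, we get $D\le pH\le(pt+1)n\le-n$.

\medskip\noindent\emph{Case 2: $C_0/\sqrt p\le t\le1$.}
For $y<0$ we have $\psi(y)\ge2y\ge-(y-pt)^2/(2pt)$. By \eqref{eq:fields}, the negative $y_i$ contribute at least $-C_1n/(2t)$ to $D$.

For $y\ge0$ we have $\psi(y)\ge ye^{-2\beta y}\ge0$. By \eqref{eq:fields}, at least $n/2$ indices satisfy $|y_i-pt|\le\sqrt{2C_1p}\le pt/2$. Since $\beta\sqrt p\le\ell/\sqrt p$ is small, each of them contributes at least $\frac14pt\,e^{-2\beta pt}$. Thus
\[
\frac Dn\ge\frac1{8t}\Big(pt^2e^{-2\beta pt}-4C_1\Big).
\]
The function $t\mapsto pt^2e^{-2\beta pt}$ is log-concave. It is at least $C_0^2/2=8C_1$ at $t=C_0/\sqrt p$, and at least $p^{0.1}\geq 8C_1$ at $t=1$. Hence $D\ge n/8$.

\medskip\noindent\emph{Case 3: $1<t\le1.2$.}
Both $\cE(\vphi)$ and $\EE_\mu[\vphi^2]$ are additive over the connected components of $A_t$. We may therefore assume that $\vphi$ is supported in one component. By Lemma \ref{lem:replicas}(a), this component has diameter less than $n/p$. The plan is to show that thermal noise keeps independent samples from $\nu$ apart, and that this limits their energy.

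Define $q$ by
\begin{equation}\label{eq:q}
1-q=\sech^2(\beta pt)\,e^{-2\beta\sqrt{C_1p}} .
\end{equation}
The function $\log\sech^2$ is $2$-Lipschitz, so $s_i=\sech^2(\beta y_i)\ge\sech^2(\beta pt)e^{-2\beta|y_i-pt|}$. By Jensen's inequality and \eqref{eq:fields}, $\frac1n\sum_is_i\ge1-q$. In other words,
\begin{equation}\label{eq:mq}
|m(x)|^2\le qn\qquad\text{on }A_t .
\end{equation}

Let $x,x'$ be independent samples from $\nu$, and set $G=(\rho(x,x')-q)_+\in[0,1]$. Flipping one coordinate changes $G$ by at most $2/n$. If we replace $G$ by its value at $x_i=1$, then the expectation of $G\,(x_i-m_i^\nu(x))\,x_i'$ becomes zero. So this expectation is at most $4/n$. Averaging over $i$ and applying Lemma \ref{lem:local},
\[
\frac1n\EE\big[G\,\langle x-m(x),x'\rangle\big]\le\frac4n+2\sqrt\eta .
\]
The same argument in the variable $x'$ gives the same bound for $\frac1n\EE[G\,\langle m(x),x'-m(x')\rangle]$. We add the two bounds and use \eqref{eq:mq} to get
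\[
\EE[G^2]=\EE\big[G\,(\rho(x,x')-q)\big]\le\frac1n\EE\big[G\,\big(\langle x,x'\rangle-\langle m(x),m(x')\rangle\big)\big]\le\frac8n+4\sqrt\eta .
\]

For small $\eta$, Markov's inequality now shows that, with positive probability, $k=\lfloor\sqrt p\rfloor$ independent samples from $\nu$ have all pairwise overlaps at most $q+p^{-2}$. These overlaps are also at least $1-2/p$, by the diameter bound. Hence $q\ge1-3/p$, and in particular $q^p\ge e^{-4}$. Lemma \ref{lem:replicas}(b) gives
\[
k\Big(t-\frac1p\Big)\le\Big(1+\frac{C\ell}{\sqrt p}\Big)E_*\big(k+k^2(q+p^{-2})^p\big)^{1/2},
\qquad\text{so}\qquad
t\le\Big(1+\frac{C\ell}{\sqrt p}\Big)E_*\,q^{p/2}.
\]

Write $\sqrt q=r=\tanh a$, and note that $a\ge2$. Since $\beta E_*\le(1-\eps)\bcw$, the definition of $\bcw$ yields
\[
\beta pt\le(1-\eps)\Big(1+\frac{C\ell}{\sqrt p}\Big)\bcw\,p\,r^{p-1}\le\Big(1-\frac\eps2\Big)a .
\]
Finally, $1-q=\sech^2a$, so \eqref{eq:q} implies
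\[
2\beta\sqrt{C_1p}=\log\frac{\sech^2(\beta pt)}{\sech^2a}\ge2\int_{(1-\eps/2)a}^a\tanh u\,du\ge\eps .
\]
The left side is at most $C\ell/\sqrt p$, while $\eps=p^{-1/4}$. This is a contradiction.
\end{proof}

\begin{Cor}\label{cor:energy}
The set $B_{\mathrm{en}}=\{|H|\ge C_0n/\sqrt p\}$ is transient, and $|\beta\nabla H|^2\le C\ell^2n/p$ outside it.
\end{Cor}
\begin{proof}
Cover $B_{\mathrm{en}}$ by at most $Cp$ sets of the form $\{|H/n-t|\le\frac1{2p}\}$, with $C_0/\sqrt p\le|t|\le1.2$. By \eqref{eq:lip}, for a small $\delta=\delta(p)$, the $\delta n$-neighborhood of each lies in the corresponding $A_t$. Apply Proposition \ref{prop:shell} and Lemma \ref{lem:cutoff}. The gradient bound follows from \eqref{eq:grad}.
\end{proof}

\subsection{Sets of small volume}
\begin{Prop}\label{prop:small}
Every set with at most $2^ne^{-2n\ell^3/p}$ points is transient. In particular, $B_{\mathrm{Hess}}$ is transient.
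\end{Prop}
\begin{proof}
Choose $\delta>0$ with $\ent(\delta)\le\ell^3/p$. The $\delta n$-neighborhood $A$ of the set has at most $2^ne^{-n\ell^3/p}$ points. By Lemma \ref{lem:cutoff}, it suffices to show that $A$ is repelling.

Let $\nu=\vphi^2\mu$ be supported in $A$, and let $\pi$ be the uniform measure on $\DC$. Then $\mathrm{KL}(\nu\|\pi)\ge n\ell^3/p$. Since $\pi$ is a product measure, $\mathrm{KL}(\nu\|\pi)$ is at most the sum of the expected relative entropies of the one-site conditional laws (tensorization of entropy \cite{BLM}). A law on $\{-1,1\}$ with mean $u$ has relative entropy at most $u^2$. Hence, by Lemma \ref{lem:local} and Corollary \ref{cor:energy},
\begin{align*}
\frac{n\ell^3}p\le\EE_\nu|m^\nu|^2\le2\EE_\nu|m|^2+8\cE(\vphi)
&\le\frac{C\ell^2n}p+2n\,\nu(B_{\mathrm{en}})+8\cE(\vphi)\\
&\le\frac{C\ell^2n}p+C'\big(\cE(\vphi)+1\big).
\end{align*}
Since $p$ is large, this forces $\cE(\vphi)\ge c'n$.
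\end{proof}

\section{Spectral gap estimates}\label{sec:gap}
\subsection{A criterion for large Hessians -- Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}
In this subsection $\EE=\EE_\mu$, and $C',c'$ depend only on $p,M,K$. We may assume that $M^4\le c\sqrt p$ for a small universal $c$, and that $n$ is large in terms of $p,M,K$. Otherwise the claim is empty.

Fix $f:\DC\to\RR$. Write $u_i=\partial_if$, $f_{ij}=\partial_i\partial_jf$ and $v_i=s_iu_i$, and define
\[
P=\sum_is_iu_i^2,\qquad Q=\sum_{i,j}s_is_jf_{ij}^2,\qquad R=\sum_ks_k|\partial_kv|^2 .
\]
Thus $\EE P=\cE(f)$ and $|v|^2\le P$. We call a quantity \emph{negligible} if its absolute value is at most $C'n^{-1/2}\,\EE[P+Q]$. We will use the identities
\begin{equation}\label{eq:ibp}
\EE[(x_i-m_i)F]=\EE[s_i\,\partial_iF],\qquad\partial_i(FG)=F(x^{\oplus i})\,\partial_iG+G\,\partial_iF,
\end{equation}
and $F(x^{\oplus i})=F-2x_i\partial_iF$.

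\paragraph{Pointwise bounds.}
Let $T_k=T[e_k,\cdot,\cdot]=\partial_kJ$. Since $\|z\|_x^2\le2p|z|^2$, hypothesis (A) gives $\|J\|_\op\le C'$ and $\|T_k\|_\op\le C'/\sqrt n$ everywhere.

Outside $B$, hypothesis (B) gives $|m|^2\le M^2n/p$ and $\max_{i,j}|J_{ij}|\le2M/\sqrt p$, which is small. We also have $J_{ij}^4\le8M^4/n^2+8(|J_{ij}|-M/\sqrt n)_+^4$. It follows that
\begin{equation}\label{eq:J4}
\max_i\sum_jJ_{ij}^4\le\frac{CM^4}p,\qquad\sum_{i,j}J_{ij}^4\big(m_j^2+J_{ij}^2\big)\le\frac{CM^6}{p}\qquad\text{outside }B .
\end{equation}

Flipping $x_i$ changes $\partial_jV$ by $-2x_iJ_{ij}$. The first three derivatives of $\tanh$ are bounded by $C\sech^2$, and $\log\sech^2$ is $2$-Lipschitz. Put $a_{ij}=\partial_im_j$, and let $\kappa=Ce^{C|J_{ij}|}$. Then $|a_{ij}|\le|J_{ij}|$, and Taylor's theorem gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
e^{-4|J_{ij}|}\le\frac{s_i(x^{\oplus j})}{s_i(x)}\le e^{4|J_{ij}|},\qquad
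|\partial_js_i+2s_im_iJ_{ij}|\le\kappa\,s_iJ_{ij}^2,\\
|a_{ij}-s_jJ_{ij}|\le\kappa\,s_jJ_{ij}^2\big(|m_j|+|J_{ij}|\big).
\end{gathered}
\end{equation}
Here $\kappa\le C$ outside $B$ and $\kappa\le C'$ everywhere. None of these bounds depends on the size of the local fields $\partial_iV$.

Finally, $\partial_kv_i=s_i(x^{\oplus k})f_{ik}+u_i\partial_ks_i$, and so
\begin{equation}\label{eq:R}
R\le C(Q+M^2P)\ \text{ outside }B,\qquad R\le C'(P+Q)\ \text{ everywhere}.
\end{equation}

We first dispose of the set $B$ and of the radial part of $v$.

\begin{Lem}\label{lem:negl}
The quantity $\EE[\one_B(P+\sqrt{PQ})]$ is negligible. Moreover, $\EE\|v\|_x^2\le3M^2\,\EE P$ up to a negligible error.
\end{Lem}
\begin{proof}
Let $\vphi_i=\sqrt{s_i}\,u_i$, so that $\sum_i\vphi_i^2=P$. By \eqref{eq:ibp} and \eqref{eq:taylor}, $|\partial_k\vphi_i|\le C'\sqrt{s_i}\,(|f_{ik}|+|u_i||J_{ik}|)$. Hence $\sum_i\cE(\vphi_i)\le C'\EE[P+Q]$. Applying transience to each $\vphi_i$ gives $\EE[\one_BP]\le C'n^{-1}\EE[P+Q]$. The first claim follows by Cauchy--Schwarz.

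For the second claim, let $Z=\langle x-m,v\rangle$. As $v_i$ does not depend on $x_i$, \eqref{eq:ibp} gives $\EE Z^2=\sum_i\EE[s_iv_i\,\partial_iZ]$. Also,
\[
\partial_iZ=v_i+\sum_{j\ne i}\Big(\big(x_j-m_j(x^{\oplus i})\big)\partial_iv_j-a_{ij}v_j\Big),
\]
so $|\partial_iZ|\le2\sqrt n\,|\partial_iv|+C'|v|$. By \eqref{eq:R}, $\sum_is_i(\partial_iZ)^2\le C'n(P+Q)$. Therefore $\EE Z^2\le C'\sqrt n\,\EE[P+Q]$, and $\EE Z^2/n$ is negligible. Now
\[
\|v\|_x^2\le\Big(1+\frac{2p|m|^2}{n}\Big)P+\frac{2p}nZ^2 .
\]
The coefficient of $P$ is at most $3M^2$ outside $B$, and at most $1+2p$ on $B$.
\end{proof}

The next lemma is the key step. It shows that the Hessian is small on average along $v$, although it need not be small at any point.

\begin{Lem}\label{lem:euler}
Up to a negligible error,
\[
\big|\EE\langle v,Jv\rangle\big|\le\frac18\EE[\one_{B^c}Q]+\frac{CM^4}{\sqrt p}\EE P .
\]
\end{Lem}
\begin{proof}
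The entries of $J$ are homogeneous of degree $p-2$, so $(p-2)J=\sum_kx_kT_k$. The matrix $T_k$ does not depend on $x_k$. Writing $x_k=m_k+(x_k-m_k)$ and using \eqref{eq:ibp},
\begin{equation}\label{eq:euler}
(p-2)\,\EE\langle v,Jv\rangle=\EE\,T[m,v,v]+2\,\EE\sum_ks_k\langle T_kv,\partial_kv\rangle-2\,\EE\sum_kx_ks_k\langle\partial_kv,T_k\partial_kv\rangle .
\end{equation}
The last sum is at most $C'n^{-1/2}R$ in absolute value, so its expectation is negligible. On $B$, the first two integrands are bounded by $C'(P+\sqrt{PQ})$, by (A) and \eqref{eq:R}. So their contribution from $B$ is negligible as well.

Outside $B$ we have $\|m\|_x\le\sqrt{2p}\,|m|\le M\sqrt{2n}$. Then (A) and \eqref{eq:R} give
\begin{gather*}
|T[m,v,v]|\le CM^2\sqrt p\,\|v\|_x^2,\\
\Big|\sum_ks_k\langle T_kv,\partial_kv\rangle\Big|\le\|T[v,\cdot,\cdot]\|_{\HS}\sqrt R\le CM\sqrt p\,\|v\|_x\big(\sqrt Q+M\sqrt P\big).
\end{gather*}
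After dividing by $p-2\ge p/3$, the first two integrands in \eqref{eq:euler} are together at most
\[
\frac Q8+\frac{CM^2}{\sqrt p}\big(\|v\|_x^2+P\big)
\]
in absolute value. Lemma \ref{lem:negl} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $D_if=(x_i-m_i)u_i$, so that $-\cL f=\sum_iD_if$ and $\sum_i\EE(D_if)^2=\EE P$. For $i\ne j$, \eqref{eq:ibp} gives
\[
\EE[D_if\,D_jf]=\EE\big[s_iu_i\,\partial_i(D_jf)\big]=\EE\Big[s_iu_i\big((x_j-m_j+2x_ia_{ij})f_{ij}-a_{ij}u_j\big)\Big].
\]
In the term containing $x_j-m_j$, we integrate by parts in $x_j$. In the term containing $x_i$, no other factor depends on $x_i$, so we may replace $x_i$ by $m_i$. The result is
\begin{equation}\label{eq:twospin}
\EE[D_if\,D_jf]=\EE\Big[s_i(x^{\oplus j})s_jf_{ij}^2-s_ia_{ij}u_iu_j+\big(s_j\partial_js_i+2s_im_ia_{ij}\big)u_if_{ij}\Big].
\end{equation}
We sum over $i\neq j$ and treat the three terms using \eqref{eq:taylor}.

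The first sum is at least $Q/2$ outside $B$, and at least $c'Q$ everywhere.

The second sum equals $-\langle v,Jv\rangle$, up to an error of at most
\[
\sum_{i,j}\kappa\,|v_i||v_j|J_{ij}^2\big(|m_j|+|J_{ij}|\big).
\]
Outside $B$ this is at most $CM^3p^{-1/2}P$, by Cauchy--Schwarz and \eqref{eq:J4}. On $B$ it is at most $C'P$, because the matrix $(J_{ij}^2)$ has row sums at most $C'$.

In the third sum, the terms of first order in $J_{ij}$ cancel. Thus
\[
|s_j\partial_js_i+2s_im_ia_{ij}|\le Cs_is_jJ_{ij}^2\qquad\text{outside }B,
\]
and the same bound holds on $B$ with $C'$ in place of $C$. By Cauchy--Schwarz and \eqref{eq:J4}, the absolute value of the third sum outside $B$ is at most
\[
C\sqrt{PQ}\,\max_i\Big(\sum_jJ_{ij}^4\Big)^{1/2}\le\frac Q8+\frac{CM^4}{p}P .
\]
On $B$ it is at most $C'\sqrt{PQ}$.

Combining these estimates with Lemmas \ref{lem:negl} and \ref{lem:euler}, we obtain
\[
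\EE(\cL f)^2\ge\Big(1-\frac{CM^4}{\sqrt p}\Big)\EE P+\frac14\EE[\one_{B^c}Q]+c'\,\EE[\one_BQ]-\frac{C'}{\sqrt n}\EE[P+Q].
\]
For large $n$, the terms involving $Q$ have a non-negative sum and can be dropped. Now take $f$ to be an eigenfunction of $-\cL$ with eigenvalue $\gap$. Then $\EE(\cL f)^2=\gap\cdot\EE P$ and $\EE P>0$, which proves the theorem.
\end{proof}

\subsection{Spectral gap of the \texorpdfstring{$p$}{p}-spin glass}
\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We apply Theorem \ref{thm:criterion} with $V=\beta H$, $M=\ell^4$ and $B=B_{\mathrm{en}}\cup B_{\mathrm{Hess}}$. Since $\beta\le\ell/p$, hypothesis (A) follows from Lemma \ref{lem:global}. The set $B$ is transient by Corollary \ref{cor:energy} and Proposition \ref{prop:small}. The three inequalities in (B) hold outside $B$, by Corollary \ref{cor:energy} and the definition of $B_{\mathrm{Hess}}$. Hence, with high probability,
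\[
\gap\ge1-\frac{C\ell^{16}}{\sqrt p}-\frac{C'}{\sqrt n}\ge1-p^{-1/3}.
\]
Lemma \ref{lem:global} also gives $\min_x\mu_\beta(x)\ge2^{-n}e^{-2.4\beta n}$, so the mixing time bound follows from \eqref{eq:tmix}.
\end{proof}

\section{A Curie--Weiss bottleneck}\label{sec:CW}
We now show that, near a configuration of almost maximal energy, $H$ is close to a Curie--Weiss potential. The strategy is that of \cite{KW}, with error terms small enough to match Proposition \ref{prop:shell}.

\begin{Lem}\label{lem:deep}
With high probability there are two points at distance at least $n\ell/(2p)$ from each other, such that each of them, denoted $\sigma$, satisfies
\begin{gather}
H(\sigma)\ge(1-C\ell^2/p)E_*n,\label{eq:deep}\\
|H(x)-\rho(x,\sigma)^pH(\sigma)|\le C\ell n/\sqrt p\qquad\text{whenever }d(x,\sigma)\le n/p .\label{eq:cw}
\end{gather}
\end{Lem}
\begin{proof}
A greedy construction gives a deterministic set of at least $2^{n-1}e^{-n\ell^2/p}$ points whose pairwise overlaps satisfy $|\rho|\le1-\ell/p$. Distinct points $x,y$ of this set have $|\rho(x,y)|^p\le1/p$, so $\EE(H(x)-H(y))^2\ge2n(1-2/p)$. Split the set into two halves.

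By the Sudakov--Fernique inequality \cite{BLM}, the expected maximum of $H$ on either half is at least that of the same number of independent $\mathcal N(0,n(1-2/p))$ variables. The latter is at least $(1-C\ell^2/p)E_*n$. By Gaussian concentration, after increasing $C$, each half contains a point satisfying \eqref{eq:deep} with high probability.

Next, for any $\sigma,x$ with $d(x,\sigma)\le n/p$, consider the two variables
\[
H(\sigma)\pm\frac\ell{\sqrt p}\big(H(x)-\rho(x,\sigma)^pH(\sigma)\big).
\]
By \eqref{eq:compare}, each has variance at most $n(1+\ell^2/p)$. There are at most $2^ne^{2n\ell/p}$ pairs $(\sigma,x)$. So with high probability all these variables are at most $(1+C\ell^2/p)E_*n$. Subtracting \eqref{eq:deep} gives \eqref{eq:cw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $g$, $r_*$ and $w$ be as in Lemma \ref{lem:CW} below. Let $\sigma$ be either point from Lemma \ref{lem:deep}, and set $b=\beta H(\sigma)/n$. By \eqref{eq:deep}, $b\ge\beta$ and $b\ge(1+\eps/2)\bcw$. Consider the Curie--Weiss free energy
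\[
F(r)=br^p+\ent\Big(\frac{1-r}2\Big),\qquad F'(r)=pr^{p-1}\big(b-g(r)\big).
\]
On $[r_*,r_*+w]$, Lemma \ref{lem:CW} gives $r^{p-1}\ge\frac12$ and $b-g(r)\ge b\eps/5$. Thus
\[
F(r_*+w)-F(r_*)\ge\frac{bp\eps w}{10}\ge\frac{\beta p^{-3/8}}{10\,\ell}.
\]

Let $S_1$ and $S_2$ be the Hamming spheres around $\sigma$ with radii $\lfloor n(1-r_*)/2\rfloor$ and $\lfloor n(1-r_*-w)/2\rfloor$. Both radii are less than $n/p$. By \eqref{eq:cw} and Stirling's formula,
\[
\frac1n\log\frac{\mu_\beta(S_2)}{\mu_\beta(S_1)}\ge F(r_*+w)-F(r_*)-\frac{C\beta\ell}{\sqrt p}-o(1)\ge c' .
\]
Let $A$ be the ball with outer layer $S_1$, so that $S_2\subset A$. The balls around the two points are disjoint, so we may choose $\sigma$ with $\mu_\beta(A)\le\frac12$. Then
\[
\gap\le\frac{\cE(\one_A)}{\var_{\mu_\beta}(\one_A)}\le\frac{2n\,\mu_\beta(S_1)}{\mu_\beta(S_2)}\le2ne^{-c'n}.\qedhere
\]
\end{proof}

\appendix
\section{The Curie--Weiss threshold}\label{sec:app}
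\begin{Lem}\label{lem:CW}
Let $r_*$ minimize $g(r)=\artanh(r)/(pr^{p-1})$ on $(0,1)$, and set $w=\sqrt\eps/(p\ell)$. As $p\to\infty$,
\[
1-r_*=\frac{1+o(1)}{p\ell},\qquad2p\,\bcw=\ell+\log\ell+1+\log2+o(1).
\]
Moreover, for large $p$, we have $g\le(1+\eps/4)\bcw$ on $[r_*,r_*+w]$.
\end{Lem}
\begin{proof}
Write $a(r)=\artanh r$. Evaluating $g$ at $1-1/(p\ell)$ shows that $p\bcw\le(1+o(1))\ell/2$. Since $a(r)\ge r$, we get $r_*^{p-2}\ge1/\ell$, and so $1-r_*\le\log(\ell)/(p-2)$. Hence $a(r_*)\ge(1-o(1))\ell/2$. Also $a(r_*)\le p\bcw$, so $a(r_*)\sim\ell/2$.

The condition $g'(r_*)=0$ reads $r_*=(p-1)(1-r_*^2)a(r_*)$, which gives the first claim. It follows that $2a(r_*)=\log(2p\ell)+o(1)$ and $r_*^{1-p}=1+(1+o(1))/\ell$. The product of these two quantities is $2p\bcw$, which gives the second claim.

Finally, $w=o(1-r_*)$. So on $[r_*,r_*+w]$,
\[
(\log g)''\le\frac{a''}{a}+\frac{p-1}{r^2}\le Cp^2\ell .
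\]
Since $g'(r_*)=0$, we get $\log(g/\bcw)\le Cp^2\ell w^2=C\eps/\ell$ on this interval.
\end{proof}

\end{document}
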